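\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\Kos}{\mathcal K}
\newcommand{\Oi}{\Omega^\infty}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\holim}{holim}

\title{Unstable $v_n$-torsion and chromatic completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a space and let $p$ be any prime. By resolving algebras over the monad
$\Oi(MU\wedge-)$, we prove that no nonzero element of $BP_n(X)$ is annihilated by a power of
$v_n$, which answers a question of D.~C.~Johnson. We also prove that the chromatic tower of
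every suspension spectrum converges.
\end{abstract}

\maketitle

\section{Introduction}

An old question of D.~C.~Johnson, recorded in \cite{Wi82} and \cite{Ho}, asks whether a nonzero
class $x\in BP_n(X)$, where $X$ is a space, always satisfies $v_n^kx\neq0$ for all $k$. In their
proof of the Conner--Floyd conjecture, Ravenel and Wilson \cite{RW80} established this for the
fundamental class of $K(\Z/p,n)$, and hence for every $x$ with nonzero image in mod $p$ homology.
As far as we know, the general case has remained open. We show that the answer is yes at all
primes. The proof requires a statement about a whole family of homology theories.

Let $R=MU_{(p)}$ and $v_0=p$. Define $R$-modules $\Gamma_m$ by taking $\Gamma_0=R$ and letting
$\Gamma_{m+1}$ be the fiber of $\Gamma_m\to v_m^{-1}\Gamma_m$. Thus
$\Gamma_m=\Sigma^{-m}R/(v_0^\infty,\dots,v_{m-1}^\infty)$. An element is \emph{$v_n$-torsion} if
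some power of $v_n$ annihilates it. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be a pointed space and let $0\le m\le n$. For $j\le n$, the group
$\pi_j(\Gamma_m\wedge X)$ contains no nonzero $v_n$-torsion element. In particular, no nonzero
element of $BP_n(X)$ is $v_n$-torsion.
\end{thm}

The case $m=0$ is Johnson's question. The opposite case $m=n$ controls the tower of chromatic
localizations $L_n$. Hopkins and Ravenel proved that this tower converges for finite spectra
\cite[Theorem~7.5.7]{Ra}, and Barthel \cite{Ba} extended this to connective spectra whose
$BP$-homology has finite projective dimension. Suspension spectra are known to be harmonic
\cite{HR}, but for harmonic spectra in general the tower need not converge \cite{Ba}.

\begin{cor}\label{convergence}
For every pointed space $X$, the map
\[
\Sigma^\infty X_{(p)}\longrightarrow \holim_n L_n\Sigma^\infty X
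\]
is an equivalence.
\end{cor}

Here are some illustrations. We write $I_n=(v_0,\dots,v_{n-1})$.
\begin{itemize}
\item The annihilator of a nonzero element of a $BP_*BP$-comodule has radical $I_h$ for some
$0\le h\le\infty$ \cite{La}. So Theorem~\ref{main} says that the annihilator of every nonzero class
in $BP_n(X)$ is contained in $I_n$. In particular, the choice of the generator $v_n$ is immaterial.

\item The class of the $n$-torus in $BP_n(B(\Z/p)^n)$ is nonzero and is annihilated by $I_n$
\cite{CF}. For this class the theorem is the Conner--Floyd conjecture. The $(n+1)$-torus shows that
the bound $j\le n$ is sharp.

\item The bordism of $K(\Z,3)$ and of $K(\Z/p,2)$ has infinite projective dimension \cite{JW}.
Their chromatic towers converge nevertheless.
\end{itemize}

The method can be phrased in terms of homotopy coherent monads. For a structured ring spectrum $E$,
the functor $\Oi(E\wedge-)$ of \cite{BT} is a monad up to coherent homotopy. Bauer and Libman
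\cite{BL} use this coherence to form genuine resolutions, and to return the result of a completion
to the same construction as a new input. We take $E=R$ and work with
algebras over the monad. Their operad $\hat A$ is not needed for this. Homomorphisms
out of $\pi_n(\Gamma_m\wedge X)$ are classified by such an algebra $W_m$. We regard $W_m$ as a space
again and map it to the next one:
\[
X\longrightarrow W_0\longrightarrow W_1\longrightarrow\dots\longrightarrow W_n.
\]
In this language, Johnson's question asks whether the unit of the periodic monad
$\Oi(v_n^{-1}R\wedge-)$ has a retraction at $W_0$; see Corollary~\ref{retract}.

The difficulty is that a $v_n$-torsion class lifts from $\Gamma_m$ to $\Gamma_{m+1}$, but the lift
need not be $v_n$-torsion. A resolution of $W_m$ shows that the obstruction dies in $W_{m+1}$
(Theorem~\ref{onto}). A resolution of $W_n$ shows that its homology is even, so that no torsion is
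left at the end (Theorem~\ref{even}). Both computations start from the Hopf ring of Ravenel and
Wilson \cite{RW77}. Their closest precursors are the work of Wilson \cite{Wi75} and of Kashiwabara
and Wilson \cite{KW} on the spaces of $BP\langle q\rangle$ and of its Brown--Comenetz dual, and the
results of \cite{HH,Go} on Landweber exact spectra.

Connectivity alone would not suffice for either result. All of $BP_*(H\F_p)$ is $v_n$-torsion for
every $n$, and the chromatic tower of $H\F_p$ is trivial.

\section{Chromatic modules}\label{s:chromatic}

This section fixes conventions and records the stable results that we quote.

Spectra are $p$-local, and spaces are pointed and have the homotopy type of CW-complexes. Homology
is reduced, except when we speak of the Pontryagin algebra of a loop space. The unreduced form of
Theorem~\ref{main} follows by adding a base point. Modules over $R$ are meant in the sense of
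\cite{EKMM}, and we write $Y_*=\pi_*Y$. An $R$-module is \emph{even} or \emph{odd} if its homotopy
is concentrated in degrees of that parity, and \emph{free} if it is a wedge of suspensions of $R$.

Let $L=R_*$, and let $BP_*\to L$ classify the $p$-typification of the universal formal group law.
The $v_i\in L$ are the images of the Hazewinkel generators. The ring $L$ is polynomial over $BP_*$,
and for every spectrum $X$ we have
\begin{equation}\label{split}
R_*(X)\cong L\otimes_{BP_*}BP_*(X).
\end{equation}

\begin{defn}
A graded $L$-module $M$ is \emph{$h$-regular} if $v_i$ is injective on $M/I_iM$ for $0\le i<h$. We
put $M/I_0^\infty=M$ and let $M/I_{i+1}^\infty$ be the cokernel of
$M/I_i^\infty\to v_i^{-1}M/I_i^\infty$.
\end{defn}

Suppose that $M$ is $h$-regular and $i\le h$. Then $M/I_i^\infty=M\otimes_LL/I_i^\infty$ has an
exhaustive increasing filtration whose quotients are sums of the shifted modules
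\begin{equation}\label{filtration}
v_0^{-a_0}\cdots v_{i-1}^{-a_{i-1}}\cdot M/I_iM,\qquad a_0,\dots,a_{i-1}\ge1,
\end{equation}
because $\Tor_1^L(M,L/I_i)=0$. It follows that for $i<h$ we have exact sequences
\begin{equation}\label{ses}
0\to M/I_i^\infty\to v_i^{-1}M/I_i^\infty\to M/I_{i+1}^\infty\to0.
\end{equation}
In particular $\pi_*\Gamma_m=\Sigma^{-m}L/I_m^\infty$. The definition of $\Gamma_m$ gives cofiber
sequences of $R$-modules
\begin{equation}\label{cofiber}
\Sigma^{-1}v_m^{-1}\Gamma_m\xrightarrow{\ \delta\ }\Gamma_{m+1}\xrightarrow{\ \partial\ }
\Gamma_m\longrightarrow v_m^{-1}\Gamma_m.
\end{equation}

Let $C_nX$ be the fiber of $X\to L_nX$, with $C_{-1}X=X$, and let $J$ be the fiber of the unit
$S\to R$.

\begin{thm}\label{known}\
\begin{enumerate}
\item\label{k:smash} $C_nX\simeq C_nS\wedge X$, and there are equivalences of $R$-modules
$\Gamma_m\simeq R\wedge C_{m-1}S$ under which $\partial$ is induced by $C_mS\to C_{m-1}S$
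\cite[Theorems~7.5.2 and 7.5.6]{Ra}, \cite[\S6]{GM}.

\item\label{k:nil} $L_nS$ lies in the thick ideal generated by $R$ \cite[Chapter~8]{Ra}. Hence there
is an integer $e(n)$ such that $J^{\wedge s}\wedge L_nS\to L_nS$ is null for $s\ge e(n)$.

\item\label{k:JY} A $v_n$-torsion element of a $BP_*BP$-comodule is $v_m$-torsion for all $m\le n$
\cite{JY}.

\item\label{k:HS} If $N$ is a $BP_*BP$-comodule with $E(m)_*\otimes_{BP_*}N=0$, then every element
of $N$ is $v_m$-torsion \cite{JY,HS}.
\end{enumerate}
\end{thm}

By \eqref{split} and part~(\ref{k:smash}), the conclusion of part~(\ref{k:JY}) holds in each of the
modules $\pi_*(\Gamma_i\wedge X)$.

We write $Y^\vee$ for the Brown--Comenetz dual of an $R$-module $Y$. It is an $R$-module with
\begin{equation}\label{dual}
[X,\Sigma^nY^\vee]\cong\Hom\bigl(\pi_n(Y\wedge X),\Q/\Z_{(p)}\bigr),
\end{equation}
naturally in the spectrum $X$ and in $Y$.

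\begin{lem}\label{duals}
The module $M=\pi_*\Gamma_m^\vee$ is concentrated in degrees congruent to $m$ modulo $2$ and is
$m$-regular. Moreover, $M/I_m^\infty$ vanishes above degree $m$.
\end{lem}

\begin{proof}
The parity is clear. Let $N_i\subseteq\pi_*\Gamma_m$ be the submodule annihilated by $I_i$. Then
$M/I_iM$ is the Pontryagin dual of $N_i$. For $i<m$, multiplication by $v_i$ is surjective on $N_i$,
so it is injective on $M/I_iM$. Put $d=|v_0|+\dots+|v_{m-1}|$. The module $N_m$ is a copy of $L/I_m$
generated by $(v_0\cdots v_{m-1})^{-1}$, in degree $-m-d$. Hence $M/I_mM$ vanishes above degree
$m+d$, and the last assertion follows from \eqref{filtration}.
\end{proof}

\section{The bordism monad and its linearization}\label{s:monad}

\subsection{Algebras coming from free modules}

The adjunction between spaces and $R$-modules has the coherent monad $\Oi(R\wedge-)$, and $\Oi Y$ is
an algebra over it for every $R$-module $Y$. We will resolve these algebras by the ones which come
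from free modules, so we begin with the homology of the latter.

Throughout this section we fix $1\le m\le\infty$ and write $K=K(m)$, where $K(\infty)=H\F_p$. We
regard $K$ as an associative $R$-ring spectrum \cite{St}; commutativity is never required. For finite
$m$ we set the periodicity element of $K_*$ equal to $1$. Then $K$-homology takes values in
$\F_p$-vector spaces which still have a parity. Let $H_m$ be the formal group law of $K$ over $\F_p$.
It is the Honda law for finite $m$ and the additive law for $m=\infty$.

\begin{defn}\label{defA}
Let $A$ be the $L/p$-algebra generated by $b_1,b_2,\dots$, subject to the relations which say that
$\sum b_it^i$ is a homomorphism from $H_m$ to the universal formal group law. We grade $A$ by
\emph{weight}: each $b_i$ has weight $1$, and an element of degree $2k$ in $L$, or in any even
$L$-module, has weight $-k$. A superscript denotes the part of a given weight.
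\end{defn}

\begin{thm}[Wilson, Ravenel--Wilson]\label{RW}
The spaces $\Oi\Sigma^kR$, $k\in\Z$, have free $\Z_{(p)}$-homology. The Hopf algebra
$K_*(\Oi\Sigma^{2k+1}R)$ is the exterior algebra on its primitives, and these are of odd degree. The
direct sum over $k$ of the spaces of primitives, with the action of $L$ induced by its action on $R$,
is isomorphic to $A$. The $k$th summand corresponds to $A^k$.
\end{thm}

See \cite{Wi73} and \cite[\S4]{RW77}. The ring $A$ is obtained from the Hopf ring
$MU_*(\Oi\Sigma^{2*}MU)$ by passing to indecomposables, as in \cite[\S16]{BJW}, and then changing
coefficients to $K$. Homology suspension identifies it with the primitives of the odd spaces.

If $F$ is an even free $R$-module, then $\Oi\Sigma F$ is a weak product of the odd spaces in
Theorem~\ref{RW}. The primitives of its $K$-homology form an additive functor of $F$ which preserves
wedges. Such a functor is determined by its restriction to the modules $\Sigma^{2k}R$. We therefore
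have an isomorphism of algebras, natural in $F$,
\begin{equation}\label{free}
K_*(\Oi\Sigma F)\cong\Lambda\bigl((A\otimes_LF_*)^0\bigr),
\end{equation}
where the exterior generators are odd.

\subsection{A Koszul resolution}

To extend \eqref{free} to other modules we need the following vanishing result.

\begin{prop}\label{tor}
Let $M$ be an even $L$-module and let $t>0$.
\begin{enumerate}
\item\label{t:finite} If $m<\infty$ and $M$ is $m$-regular, then $\Tor_t^L(A,M)=0$.
\item\label{t:infinite} If $m=\infty$, $M$ is $n$-regular, and $M/I_n^\infty$ vanishes above degree
$2n-2$, then $\Tor_t^L(A,M)^0=0$.
\end{enumerate}
\end{prop}

We first rewrite $A$ by means of Cartier theory \cite[\S27]{Ha}. Let $B$ be an $L/p$-algebra, and
let $C$ be the group of $p$-typical curves in the resulting formal group law over $B$. It carries
additive operators $\mathsf F$, $\mathsf V$ and $[c]$ for $c\in B$, with
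\[
\mathsf F[c]=[c^p]\mathsf F,\qquad [c]\mathsf V=\mathsf V[c^p],\qquad
\mathsf F\mathsf V=\mathsf V\mathsf F.
\]
The last identity holds because $p=0$ in $B$. The $p$-typification gives a curve $\gamma_0$ such that
\[
\mathsf F\gamma_0=\sum_{i\ge1}\mathsf V^{i-1}[v_i]\gamma_0
\]
and such that every $\gamma\in C$ is uniquely of the form $\sum_{j\ge0}\mathsf V^j[c_j]\gamma_0$. The
coordinate $c_j$ identifies $\mathsf V^jC/\mathsf V^{j+1}C$ with the additive group of $B$.

Put $\Phi=\mathsf F-\mathsf V^{m-1}$ for finite $m$, and $\Phi=\mathsf F$ for $m=\infty$. The Cartier
module of $H_m$ has one generator and the single relation $\Phi=0$. So homomorphisms out of $H_m$
correspond to curves $\gamma$ with $\Phi\gamma=0$. In the universal case $B=L/p[c_0,c_1,\dots]$,
define $r_i\in B$ by
\[
\Phi\Bigl(\sum_{j\ge0}\mathsf V^j[c_j]\gamma_0\Bigr)=\sum_{i\ge1}\mathsf V^{i-1}[r_i]\gamma_0.
\]
We obtain
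\begin{equation}\label{presentation}
A\cong L/p[c_0,c_1,\dots]/(r_1,r_2,\dots).
\end{equation}
The weight records the effect of rescaling the coordinate of the target formal group law, so all the
$c_j$ and all the $r_i$ have weight $1$. In the additive case, relations of this kind were analyzed in
\cite{RW77}.

Lift the $r_i$ to elements of weight $1$ in $L[c]=L[c_0,c_1,\dots]$. For $q\le\infty$, let $\Kos(q)$
be the Koszul complex over $L[c]$ on $p$ and the $r_i$ with $i\le q$. It is a complex of free
$L$-modules, and $H_0(\Kos(\infty))=A$.

\begin{lem}\label{torsionKos}
Let $h\le m$ be finite, and let $N$ be an $L$-module each of whose elements is annihilated by a power
of $I_h$. If $h<m$, assume also that $v_h$ acts invertibly on $N$. Then $H_t(\Kos(q)\otimes_LN)=0$ for
all $t>h$ and all $q$.
\end{lem}

\begin{proof}
If $h=0$, then $p$ is invertible on $N$ and the complex is acyclic. Let $h\ge1$. Filtering $N$ by the
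annihilators of the powers of $I_h$, we may assume that $I_hN=0$.

Over $L/I_h$ we have
\[
\Phi([c]\gamma_0)\equiv\mathsf V^{h-1}[\phi(c)]\gamma_0\pmod{\mathsf V^hC},\qquad
\phi(c)=\begin{cases}v_hc^{p^h}&\text{if }h<m,\\ v_mc^{p^m}-c&\text{if }h=m.\end{cases}
\]
Since $\Phi$ is additive and commutes with $\mathsf V$, it follows that modulo $I_h$
\[
r_1=\dots=r_{h-1}=0,\qquad
r_{h+j}=\phi(c_j)+g_j(c_0,\dots,c_{j-1})\quad(j\ge0)
\]
for certain polynomials $g_j$. In both cases, some coefficient of $r_{h+j}$, viewed as a polynomial in
$c_j$, acts invertibly on $N$ and on all its base changes.

We now use McCoy's lemma: if a polynomial annihilates a nonzero element of $N'[z]$, for a module $N'$,
then it annihilates a nonzero element of $N'$. Apply this with $z=c_j$ and
$N'=N[c_0,\dots,c_{j-1}]/(r_h,\dots,r_{h+j-1})$. It shows that $r_h,r_{h+1},\dots$ is a regular
sequence on $N[c]$. The remaining Koszul generators belong to $p,r_1,\dots,r_{h-1}$. There are at most
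$h$ of them, so they produce homology in degrees at most $h$.
\end{proof}

\begin{lem}\label{shift}
Let $h\le m$ be finite, let $M$ be $h$-regular, and let $t>0$. There is a weight-preserving surjection
\[
H_{t+h}(\Kos(q)\otimes_LM/I_h^\infty)\longrightarrow H_t(\Kos(q)\otimes_LM).
\]
\end{lem}

\begin{proof}
For $i<h$, Lemma~\ref{torsionKos} gives $H_{t+i}(\Kos(q)\otimes_Lv_i^{-1}M/I_i^\infty)=0$. Hence the
connecting homomorphism of \eqref{ses},
\[
H_{t+i+1}(\Kos(q)\otimes_LM/I_{i+1}^\infty)\longrightarrow H_{t+i}(\Kos(q)\otimes_LM/I_i^\infty),
\]
is surjective. Compose these maps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tor}]
Suppose that $m<\infty$. Lemmas~\ref{torsionKos} and~\ref{shift} with $h=m$ show that
$\Kos(\infty)\otimes_LM$ has no homology in positive degrees when $M$ is $m$-regular. The case $M=L$
shows that $\Kos(\infty)$ is a free resolution of $A$, and (\ref{t:finite}) follows.

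Suppose that $m=\infty$. For finite $q$ the complex $\Kos(q)$ has length $q+1$. Lemma~\ref{shift} with
$M=L$ and $h=q+1$ therefore shows that it has no homology in positive degrees. Passing to the union,
we see again that $\Kos(\infty)$ is a free resolution of $A$. By Lemma~\ref{shift}, $\Tor_t^L(A,M)^0$
is a subquotient of
\[
\bigl(\Kos(\infty)_{t+n}\otimes_LM/I_n^\infty\bigr)^0.
\]
One Koszul generator has weight $0$, while all the others and all the $c_j$ have weight $1$. So
$\Kos(\infty)_{t+n}$ has an $L$-basis in weights at least $t+n-1$. By hypothesis, $M/I_n^\infty$ lies
in weights at least $1-n$. The tensor product lies in weights at least $t>0$, which proves
(\ref{t:infinite}).
\end{proof}

\section{The homology of the algebras}\label{s:algebras}

Here we establish two properties of the spaces $\Oi Y$. Neither requires $Y$ to be connective or of
finite type, which matters because the modules $\Gamma_m^\vee$ are in general neither.

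\begin{thm}\label{even}
Let $Y$ be an even $R$-module such that $Y_*$ is $n$-regular and $Y_*/I_n^\infty$ vanishes above
degree $2n$. Then $H_*(\Oi Y;\F_p)$ is concentrated in even degrees.
\end{thm}

\begin{thm}\label{onto}
Let $0\le m<\infty$, and let $Y$ be an even or odd $R$-module such that $Y_*$ is $m$-regular. Let $F$
be a free $R$-module of the same parity, and let $F\to Y$ be a module map which is surjective on
homotopy groups. Then
\[
\pi_*(v_m^{-1}\Gamma_m\wedge\Oi F)\longrightarrow\pi_*(v_m^{-1}\Gamma_m\wedge\Oi Y)
\]
is surjective.
\end{thm}

For $Y=\Sigma^{2k}BP\langle n-1\rangle$, the hypothesis of Theorem~\ref{even} reads
$k\le1+p+\dots+p^{n-1}$. This is the range of Wilson's splitting theorem \cite{Wi75}.

Both theorems come from the next lemma, in which $K$ and $A$ are as in Section~\ref{s:monad}.

\begin{lem}\label{resolution}
Let $Y$ be an even $R$-module with $\Tor_t^L(A,Y_*)^0=0$ for all $t>0$. Let $F$ be an even free module
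and let $F\to Y$ be surjective on homotopy groups.
\begin{enumerate}
\item\label{r:odd} $K_*(\Oi\Sigma F)\to K_*(\Oi\Sigma Y)$ is surjective. Under \eqref{free} it is
identified with $\Lambda((A\otimes_LF_*)^0)\to\Lambda((A\otimes_LY_*)^0)$.
\item\label{r:even} $K_*(\Oi\Sigma^2F)\to K_*(\Oi\Sigma^2Y)$ is surjective, and its target is even.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $F_*\to Y_*$ to a free resolution $P_\bullet$ of the $L$-module $Y_*$. Realizing it step by
step gives a filtration of $Y$ whose $s$th quotient is the $s$-fold suspension of an even free module
with homotopy $P_s$ \cite[IV.5]{EKMM}. By the stable Dold--Kan correspondence
\cite[Theorem~1.2.4.1]{Lu}, this is the skeletal filtration of a simplicial $R$-module $F_\bullet$ with
$|F_\bullet|\simeq Y$. Each $F_s$ is even and free, $F_0=F$, and the normalization of $\pi_*F_\bullet$
is $P_\bullet$.

The simplicial group $\pi_iF_\bullet$ resolves $\pi_iY$ for each $i$ separately. Hence the connective
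covers of the $\Sigma F_s$ realize to the connective cover of $\Sigma Y$. The functor $\Oi$ preserves
realizations of connective spectra \cite[Proposition~1.4.3.9]{Lu}, so
\[
|\Oi\Sigma F_\bullet|\simeq\Oi\Sigma Y.
\]
By \eqref{free}, the homology spectral sequence of this simplicial space has the form
\[
E^2_s=\pi_s\Lambda(V_\bullet)\ \Longrightarrow\ K_*(\Oi\Sigma Y),\qquad
V_\bullet=(A\otimes_L\pi_*F_\bullet)^0.
\]
The simplicial vector space $V_\bullet$ has homotopy groups $\Tor_s^L(A,Y_*)^0$. It is therefore
simplicially homotopy equivalent to the constant object $V=(A\otimes_LY_*)^0$, and
$\Lambda(V_\bullet)$ is homotopy equivalent to $\Lambda(V)$. So the spectral sequence is concentrated
on the line $s=0$. Its edge map is induced by the infinite loop map $\Oi\Sigma F\to\Oi\Sigma Y$, and
thus is multiplicative. This proves (\ref{r:odd}).

The base point component of $\Oi\Sigma^2Y$ is the classifying space of $\Oi\Sigma Y$. Its bar spectral
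sequence has $E^2=\Tor^{\Lambda(V)}(\F_p,\F_p)$. As $V$ is odd, this is concentrated in even total
degree, and the spectral sequence collapses. The same holds with $F$ in place of $Y$. The surjection
$V_0\to V$ has a linear section, so $\Lambda(V_0)\to\Lambda(V)$ has a section as a map of augmented
algebras. Hence the map of $E^2$-terms is surjective, and so is the map of abutments. Finally,
$\Oi\Sigma^2F\to\Oi\Sigma^2Y$ is surjective on $\pi_0$, and translation identifies its restriction to
any component with its restriction to the base point component. This proves (\ref{r:even}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{even}]
Take $K=H\F_p$. The homotopy of $\Sigma^{-2}Y$ satisfies the hypothesis of
Proposition~\ref{tor}(\ref{t:infinite}). Apply Lemma~\ref{resolution}(\ref{r:even}) to
$\Sigma^{-2}Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{onto}]
Write $U=\Oi F$ and $W=\Oi Y$. For $m=0$, the assertion is that $U\to W$ is surjective on rational
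homology. This holds because the rational homology of $\Oi Y$ is naturally the tensor product of
$\Q[\pi_0Y]$ and the free graded commutative algebra on $\pi_{>0}Y\otimes\Q$.

Let $m\ge1$ and $K=K(m)$, now with its usual $\Z$-grading. Apply Proposition~\ref{tor}(\ref{t:finite})
and Lemma~\ref{resolution} to $\Sigma^{-1}Y$ or to $\Sigma^{-2}Y$, whichever is even. We find that
$K_*U\to K_*W$ is surjective. The space $U$ has free $\Z_{(p)}$-homology by Theorem~\ref{RW}, so
$K_*U=K_*\otimes_LR_*U$. We may therefore choose elements of $R_*U$ whose images form a basis of
$K_*W$. They define a free module $P$ and a map $P\to R\wedge U$ such that
\[
Z\wedge_RP\longrightarrow Z\wedge U\longrightarrow Z\wedge W
\]
is an equivalence for $Z=K$.

The $R$-modules $Z$ with this property are closed under suspensions, cofibers and colimits. Since
$K=E(m)/(v_0,\dots,v_{m-1})$, they include
\[
Z=E(m)\wedge_R\Gamma_m\simeq E(m)\wedge C_{m-1}S.
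\]
Consequently $E(m)_*(C_{m-1}U)\to E(m)_*(C_{m-1}W)$ is surjective. Let $N$ be the cokernel of
$BP_*(C_{m-1}U)\to BP_*(C_{m-1}W)$. By Landweber exactness, $E(m)_*\otimes_{BP_*}N=0$, so $v_m^{-1}N=0$
by Theorem~\ref{known}(\ref{k:HS}). By \eqref{split} and Theorem~\ref{known}(\ref{k:smash}), the
cokernel of the map in the statement is $L\otimes_{BP_*}v_m^{-1}N=0$.
\end{proof}

\section{The absence of torsion}\label{s:torsion}

We now prove Theorem~\ref{main}. Fix $n\ge0$, and for $0\le m\le n$ put
\[
W_m=\Oi\Sigma^n\Gamma_m^\vee.
\]
By \eqref{dual} there is a universal homomorphism
\[
\lambda_m\colon\pi_n(\Gamma_m\wedge W_m)\longrightarrow\Q/\Z_{(p)}.
\]
For a space $X$, every homomorphism $\pi_n(\Gamma_m\wedge X)\to\Q/\Z_{(p)}$ has the form $\lambda_mf_*$
for some map $f\colon X\to W_m$. This is the only step at which we use that $X$ is a space.

For $m<n$, the dual of $\partial\colon\Gamma_{m+1}\to\Gamma_m$ induces a map
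$\beta\colon W_m\to W_{m+1}$. Naturality of \eqref{dual} gives
\begin{equation}\label{compatible}
\lambda_{m+1}\circ\beta_*=\lambda_m\circ\partial
\qquad\text{on }\pi_n(\Gamma_{m+1}\wedge W_m).
\end{equation}

\begin{lem}\label{last}
$\pi_n(\Gamma_{n+1}\wedge W_n)=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{duals}, the module $\Sigma^n\Gamma_n^\vee$ satisfies the hypotheses of
Theorem~\ref{even}. So $W_n$ has no odd homology with coefficients in $\F_p$. By extensions and
filtered colimits, it has no odd homology with coefficients in any $p$-torsion group. The homotopy
groups of $\Gamma_{n+1}$ are $p$-torsion and lie in degrees congruent to $n+1$ modulo $2$. The claim
follows from the Atiyah--Hirzebruch spectral sequence.
\end{proof}

\begin{lem}\label{step}
For $m<n$, the map $\beta$ induces zero on $\pi_*(v_m^{-1}\Gamma_m\wedge-)$.
\end{lem}

\begin{proof}
Choose a free module $F$ of the same parity as $\Sigma^n\Gamma_m^\vee$, and a map
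$F\to\Sigma^n\Gamma_m^\vee$ which is surjective on homotopy groups. The module
$\Sigma^n\Gamma_{m+1}^\vee$ has the opposite parity, so the composite $F\to\Sigma^n\Gamma_{m+1}^\vee$
is null. Hence
\[
\Oi F\longrightarrow W_m\xrightarrow{\ \beta\ }W_{m+1}
\]
is null. By Lemma~\ref{duals} and Theorem~\ref{onto}, the first map is surjective on
$\pi_*(v_m^{-1}\Gamma_m\wedge-)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Replacing $X$ by $\Sigma^{n-j}X$, we may assume that $j=n$. We argue by descending induction on $m$,
for all spaces simultaneously.

Homomorphisms to $\Q/\Z_{(p)}$ separate the elements of a $\Z_{(p)}$-module, and maps of spaces
preserve $v_n$-torsion. So it is enough to show that $\lambda_m(x)=0$ for every $v_n$-torsion element
$x\in\pi_n(\Gamma_m\wedge W_m)$. Such an element is $v_m$-torsion by Theorem~\ref{known}(\ref{k:JY}).
By \eqref{cofiber} we can write
\[
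x=\partial\tilde x,\qquad\tilde x\in\pi_n(\Gamma_{m+1}\wedge W_m).
\]
If $m=n$, then $\tilde x=0$ by Lemma~\ref{last}. This starts the induction.

Let $m<n$, and choose $k$ with $v_n^kx=0$. Then $\partial(v_n^k\tilde x)=0$, so $v_n^k\tilde x=\delta y$
for some $y\in\pi_*(v_m^{-1}\Gamma_m\wedge W_m)$. Lemma~\ref{step} gives
\[
v_n^k\,\beta_*\tilde x=\delta\beta_*y=0.
\]
Thus $\beta_*\tilde x$ is a $v_n$-torsion element of $\pi_n(\Gamma_{m+1}\wedge W_{m+1})$. It vanishes
by the inductive hypothesis. From \eqref{compatible} we conclude that
\[
\lambda_m(x)=\lambda_m(\partial\tilde x)=\lambda_{m+1}(\beta_*\tilde x)=0.
\]
The assertion about $BP$ follows from the case $m=0$ and \eqref{split}.
\end{proof}

The theorem can be restated in terms of the monad $T_n=\Oi(v_n^{-1}R\wedge-)$ and its completion
$\hat T_n$, the totalization of its cobar construction \cite{BL}.

\begin{cor}\label{retract}
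For $0\le m\le n$, the unit $W_m\to T_nW_m$ has a homotopy retraction, and $W_m\to\hat T_nW_m$ is a
weak equivalence.
\end{cor}

\begin{proof}
By Theorem~\ref{main}, $\lambda_m$ extends to $\pi_n(v_n^{-1}\Gamma_m\wedge W_m)$. So the identity of
$W_m$ factors through $\Oi\Sigma^n(v_n^{-1}\Gamma_m)^\vee$. This is the infinite loop space of a
$v_n^{-1}R$-module, so any map from $W_m$ to it extends over $T_nW_m$. This gives the retraction. The
augmented cobar construction of a space of the form $T_nX$ is split, so $T_nX\to\hat T_nT_nX$ is a weak
equivalence. The same then holds for its retracts.
\end{proof}

Conversely, a retraction for $m=0$ gives back the answer to Johnson's question. It factors $\lambda_0$
through the $R$-homology of $T_nW_0$, a space with $n$-regular and indeed $v_n$-periodic homotopy; more
precisely, Lemma~\ref{resolution} is not needed here, since we use only the implication proved in
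Corollary~\ref{retract}.

\section{Convergence of the chromatic tower}\label{s:convergence}

It remains to deduce Corollary~\ref{convergence}. We compare the chromatic tower with the completion
tower of the stable monad $R\wedge-$, whose stages are the cofibers of the maps
$J^{\wedge s}\wedge X\to X$. The comparison follows the argument of Hopkins and Ravenel for finite
spectra \cite[\S8.6]{Ra}, with Theorem~\ref{main} as the new input. It gives a bound which is uniform
in the space.

\begin{thm}\label{prozero}
Let $n\ge0$ and $s=\max(n+1,e(n))$, with $e(n)$ as in Theorem~\ref{known}(\ref{k:nil}). For every space
$X$ and every $j\le n$, the map $\pi_jC_{n+s}X\to\pi_jC_nX$ is zero.
\end{thm}

\begin{proof}
Let $q\ge n$. The image of
$\partial\colon\pi_*(\Gamma_{q+1}\wedge X)\to\pi_*(\Gamma_q\wedge X)$ consists of $v_q$-torsion
elements. By Theorem~\ref{main} and Theorem~\ref{known}(\ref{k:smash}), the map
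$R_*(C_qX)\to R_*(C_{q-1}X)$ is therefore zero in degrees at most $q$. For $i\ge0$, the module
$R\wedge J^{\wedge i}$ is free on generators of nonnegative degree. Hence
\[
\pi_j(R\wedge J^{\wedge i}\wedge C_qX)\longrightarrow\pi_j(R\wedge J^{\wedge i}\wedge C_{q-1}X)
\]
is zero as well. So the image in $\pi_j(J^{\wedge i}\wedge C_{q-1}X)$ of any element of
$\pi_j(J^{\wedge i}\wedge C_qX)$ lifts to $\pi_j(J^{\wedge(i+1)}\wedge C_{q-1}X)$. We apply this $s$
times, with $q=n+s-i$ for $i=0,\dots,s-1$. It shows that the image of $\pi_jC_{n+s}X\to\pi_jC_nX$ is
contained in the image of $\pi_j(J^{\wedge s}\wedge C_nX)$.

Consider the commutative diagram
\[
\begin{array}{ccccc}
\pi_{j+1}(J^{\wedge s}\wedge L_nX)&\longrightarrow&\pi_j(J^{\wedge s}\wedge C_nX)
&\longrightarrow&\pi_j(J^{\wedge s}\wedge X)\\
\big\downarrow&&\big\downarrow&&\\
\pi_{j+1}L_nX&\longrightarrow&\pi_jC_nX,&&
\end{array}
\]
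whose top row is exact. The spectrum $J$ has no homotopy below degree $1$, and $s>j$, so the group on
the right vanishes. The left vertical map is zero because $s\ge e(n)$ and $L_nX\simeq L_nS\wedge X$.
Hence the other vertical map is zero too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{convergence}]
By Theorem~\ref{prozero}, the tower of groups $\{\pi_jC_nX\}_n$ is pro-trivial for every $j$. Its
$\lim$ and $\lim^1$ vanish, so $\holim_nC_nX\simeq*$ by the Milnor sequence. This spectrum is the fiber
of the map $\Sigma^\infty X_{(p)}\to\holim_nL_n\Sigma^\infty X$.
\end{proof}

\section*{Note on Corollary~\ref{retract}}

Only the implication from Theorem~\ref{main} to Corollary~\ref{retract} is proved above. The converse,
suggested in the introduction and in the paragraph following that corollary, is not proved and should
not be read as a result of this paper. No other statement depends on it.

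\end{document}
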